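\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Sc}{\operatorname{Sc}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Shrinkers and singularities of the K\"ahler--Ricci flow]{Complete shrinking K\"ahler--Ricci solitons and singularities of the K\"ahler--Ricci flow on compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every non-flat complete gradient shrinking K\"ahler--Ricci soliton is the singularity model of a K\"ahler--Ricci flow on a projective manifold. This follows from a convergence theorem. If a fibre of the contraction at a finite time singularity has the same complex neighbourhood as the central fibre of a shrinking soliton, then the rescaled flow converges to that soliton, at a polynomial rate and for every initial metric. No symmetry, Type I bound or asymptotic condition is assumed.
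\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A \emph{shrinker} is a complete K\"ahler manifold $(X,\omega_X)$ together with a function $f$ whose gradient is real holomorphic and which satisfies
\[
\Ric(\omega_X)+\ddb f=\omega_X .
\]
Shrinkers are studied because they model finite time singularities of the K\"ahler--Ricci (KR) flow $\partial_t\omega=-\Ric(\omega)$. In the compact case the relation is well understood: if a Fano manifold carries a shrinker, then the normalized flow in the anticanonical class converges to it. This was proved by Tian and Zhu \cite{TZ1,TZ2} for invariant initial metrics, following Perelman, and by Dervan and Sz\'ekelyhidi \cite{DS} in general; see also \cite{TZZZ}.

Many non-compact shrinkers are now known. After the examples of Feldman--Ilmanen--Knopf (FIK) \cite{FIK} and Bamler--Cifarelli--Conlon--Deruelle \cite{BCCD}, F.~Wang and X.~Zhu \cite{WZ} constructed shrinkers on toric manifolds and $\mathbf G$-manifolds of parabolic type, and Collins--Huang--Tong--Xu \cite{CHTX} constructed them on all smooth toric Fano fibrations. By a theorem of Sun and Zhang \cite{SZ}, every shrinker is a Fano fibration $\pi:X\to Y$ over an affine cone. We denote by $X_0$ the fibre over the vertex.

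Two questions connect these metrics with the flow. Does every shrinker occur as a singularity model on a compact manifold? And if the complex geometry of a singularity is that of a shrinker, must the flow converge to it?

Stolarski \cite{St} answered the first question for asymptotically conical shrinking Ricci solitons, using Ricci flows that need not be K\"ahler. The second question goes back to \cite{FIK} for the contraction of an exceptional divisor. It is a case of the conjecture in \cite[Section 6]{SZ} that the singularity model is determined by the germ of the contraction. Answers are known under Calabi symmetry \cite{Ma,GS,JST} and for surfaces \cite{BCCD,CHM,XZ2}; see \cite{XZ1} for Type I singularities, and \cite{HZ,CHL} for the structure of tangent flows.

In this paper we answer both questions for all shrinkers. From now on $X$ is non-compact, of complex dimension $n$.

\begin{theo}\label{realization}
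Let $(X,\omega_X,f)$ be a non-flat shrinker. There are a projective manifold $M^n$, an ample line bundle $L$ and a point $x\in M$ with the following property. The KR flow starting from any K\"ahler metric in $2\pi c_1(L)$ becomes singular at time $1$, and $(M,(1-t)^{-1}\omega(t),x)$ converges to $(X,\omega_X)$ in the pointed $C^\infty$ Cheeger--Gromov sense as $t\to1$.
\end{theo}

To state the convergence theorem, let $\omega(t)$, $t\in[-T,0)$, be a KR flow on a compact K\"ahler manifold $M$. We assume that
\begin{equation}\label{class}
\lim_{t\to0}[\omega(t)]=p^*[\omega_Z],
\end{equation}
where $p:M\to Z$ is a holomorphic map with connected fibres onto a normal compact K\"ahler space $(Z,\omega_Z)$. By the base point free theorem this is automatic when the initial class is a multiple of an ample class. We say that $p$ is \emph{modelled on $X$ at $z_0\in Z$} if a neighbourhood of $p^{-1}(z_0)$ is biholomorphic to a neighbourhood of $X_0$, by a map taking $p^{-1}(z_0)$ onto $X_0$. We then identify the two neighbourhoods. Let $\Phi_s$ be the flow of $\xi=\operatorname{Re}\nabla^{1,0}f$.

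\begin{theo}\label{main}
Suppose that \eqref{class} holds and that $p$ is modelled on a shrinker $X$ at $z_0$. Then there is an automorphism $\gamma$ of $X$, commuting with $\Phi_s$, such that for every compact $K\subset X$ and every $l$,
\[
\big\|\,|t|^{-1}(\gamma\circ\Phi_{\log|t|})^*\omega(t)-\omega_X\big\|_{C^l(K)}=O(|t|^\alpha)\qquad\text{as }t\to0 .
\]
The exponent $\alpha>0$ depends only on $X$.
\end{theo}

The hypothesis involves only the complex manifold and the K\"ahler class. Existence theorems for shrinkers therefore become theorems about singularities.

\begin{cor}\label{examples}
Let $\omega(t)$ be a KR flow satisfying \eqref{class} with $\dim Z>0$, starting from an arbitrary K\"ahler metric.
\begin{enumerate}
\item If $p$ is the blow-up of a manifold along a submanifold of codimension $c\ge2$, the flow is of Type I. Its model along the exceptional divisor is the product of the FIK shrinker on $\operatorname{Bl}_0\C^c$ with $\C^{n-c}$.
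\item If $p$ is a holomorphic fibre bundle whose fibre $N$ admits a KR soliton, the flow is of Type I with model $N\times\C^{\dim Z}$.
\item If $M$ is toric, the model at every fibre of $p$ is a toric shrinker.
\end{enumerate}
\end{cor}

Part (1) confirms the picture proposed in \cite{FIK} in all dimensions. In (3) the initial metric need not be torus invariant.

We prove Theorem \ref{main} by a continuity argument in the initial metric, an idea used for Fano manifolds in \cite{TZ2,TZZZ}. First we show that a flow whose potential is $C^0$-close to that of the shrinker on one parabolic neighbourhood converges to it. The proof is an improvement of flatness in the spirit of \cite{Sa,CS}. It gives openness and, after a gluing, one convergent flow in the given class.

Next we prove an a priori estimate for convergent flows. Let $\nu$ be the conjugate heat flow from the singular point. Perelman's Harnack inequality says that $-\log\nu$, viewed as a metric on $-K_X$, is a supersolution of a parabolic Monge--Amp\`ere equation. This makes a weighted sum of Gram determinants of anticanonical sections almost monotone. The sum is a version of the quantized energies of \cite{BB,BW} that needs no invariance of the metric.

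Finally we combine this estimate with Bamler's compactness theory. It controls both the geometry and the holomorphic coordinates, and shows that convergent flows come close to the shrinker before a definite time. This gives closedness.

The paper is organized as follows. In Section 2 we recall the structure of shrinkers and construct barriers. In Section 3 we study the linearized flow, and in Section 4 we prove local stability, see Theorem \ref{stability}. Section 5 sets up the continuity argument and Section 6 contains the a priori estimate, see Proposition \ref{apriori}. Theorem \ref{main} is proved in Section 7 and Theorem \ref{realization} in Section 8. Section 9 is an appendix on the examples in Corollary \ref{examples}.

\medskip
\noindent\textbf{Note.} Two recent results on shrinkers are used as inputs: the structure theorem of Sun--Zhang \cite{SZ} and the scalar curvature bound of Li--Zhang \cite{LZ}. They are stated in Section 2. We do not treat singular shrinkers, or contractions that only degenerate to a shrinker.

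\section{Setting on shrinkers}

We write $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$, $\Box=\partial_t-\Delta$ and $\Sc=\tr_\omega\Ric$. Riemannian metrics are scaled so that $\Delta$ is their Laplacian; the KR flow is then the Ricci flow. Throughout,
\[
\tau=-t,\qquad s=-\log\tau .
\]
A \emph{weight} is minus the logarithm of a volume form. If $\psi$ is a weight and $S$ is a section of $-mK_X$, then $|S|^2e^{-m\psi}$ is a function. A \emph{potential} of a KR flow on an open set is a family $\varphi(t)$ such that $\varphi/\tau$ is a weight and
\begin{equation}\label{MA}
\omega=\ddb\varphi,\qquad \partial_t\varphi=\log\omega^n .
\end{equation}
Two potentials of one flow differ by a time-independent pluriharmonic function.

\subsection{The self-similar flow}
Normalize $f$ by
\begin{equation}\label{norm}
\Delta f-|\partial f|^2+f=0,
\end{equation}
so that $\int fe^{-f}\omega_X^n=0$. Put $F=f+n$ and $W=\int_Xe^{-f}\omega_X^n$. Then $|\partial F|^2+\Sc=F$. It is known that $\Sc\ge0$ \cite{Ch}, that $f$ is proper with sublevel sets of polynomial volume growth \cite{CZ}, and that $\pi_1(X)$ is finite \cite{Wy}. We also use the following.

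\begin{theo}[\cite{SZ}, \cite{LZ}]\label{input}
Let $X$ be a shrinker.
\begin{enumerate}
\item $X$ is quasi-projective. There is a projective morphism $\pi:X\to Y$ onto a normal affine variety such that $\pi_*\mathcal O_X=\mathcal O_Y$ and $-K_X$ is $\pi$-ample. It is equivariant for an algebraic torus containing the flow of $\xi$, and the coordinate ring of $Y$ is generated by finitely many weight vectors $z_l$ of positive $\xi$-weight.
\item The scalar curvature of $X$ is bounded.
\end{enumerate}
\end{theo}

Write $|z_l|^2\circ\Phi_s=e^{\mu_ls}|z_l|^2$, fix $A\ge2\max\mu_l$, and set
\[
r^2=\Big(\sum_l|z_l|^{2A/\mu_l}\Big)^{1/A},\quad \rho=r^2+\tau,\quad B_\sigma=\{r^2\le\sigma\},\quad Q_\sigma=B_\sigma\times[-\sigma,0).
\]
The function $r$ is proper, $X_0=\{r=0\}$, and $r^2\circ\Phi_s=e^sr^2$.

The weight $\phi=f-\log\omega_X^n$ satisfies $\ddb\phi=\omega_X$ and $L_\xi\phi=f$. Hence
\[
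\bar\varphi(t)=\tau\Phi_s^*\phi-n(\tau\log\tau-\tau)
\]
is a potential of the flow $\bar\omega(t)=\tau\Phi_s^*\omega_X$. The rescalings
\[
\mathcal R_\sigma\varphi(t)=\sigma^{-1}\Phi_{\log\sigma}^*\varphi(\sigma t)+n\tau\log\sigma
\]
take solutions of \eqref{MA} on $Q_\sigma$ to solutions on $Q_1$, and they fix $\bar\varphi$. In Sections 2--4, norms and $\Box$ refer to $\bar\omega(t)$. The function $F_t=\tau F\circ\Phi_s$ satisfies
\begin{equation}\label{Ft}
\Box F_t=-n,\qquad |\partial F_t|^2\le F_t .
\end{equation}

\begin{lem}\label{basic}
\begin{enumerate}
\item $C^{-1}\rho\le F_t+\tau\le C\rho$.
\item As $t\to0$, $\bar\varphi-\tau\phi$ converges locally uniformly to a function $\bar\varphi_0$ that is pulled back from a continuous function on $Y$.
\item If $\Box v=0$ and $|v|\le1$ on $Q_\sigma$, then $|\nabla v|^2\le C/\sigma$ on $Q_{\sigma/C}$.
\end{enumerate}
\end{lem}

\begin{proof}
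We have $F-C\le\xi F\le F$. Integrating along $\Phi_s$ from a level set of $r$ on which $F\ge C+1$ shows that $1+F$ and $1+r^2$ are comparable. This is (1).

The function $\partial_t(\bar\varphi-\tau\phi)$ has time derivative $-\Sc=O(1/\tau)$, so it is locally $O(1+|\log\tau|)$. This gives the convergence in (2). The limit is plurisubharmonic, hence constant on the fibres of $\pi$.

For (3) we may take $\sigma=1$. Let $\chi$ be a cutoff function of $F_t+\tau$ supported in $\{\rho<1\}$. By \eqref{Ft}, $|\nabla\chi|+|\Box\chi|\le C$. Since $\Box|\nabla v|^2=-2|\nabla^2v|^2$, the function $\chi^2|\nabla v|^2+Cv^2$ is a subsolution, and the maximum principle applies.
\end{proof}

\subsection{Barriers}
The next lemma controls a flow up to the singular time, with no assumption on the curvature tensor of $X$.

\begin{lem}\label{barrier}
There are $\epsilon_0$ and $C$ such that the following holds for $\beta\in[0,1]$, $\theta\in(0,1]$ and $\epsilon\le\epsilon_0$. Let $\bar\varphi+w$ solve \eqref{MA} on $B_{1/2}\times[-\theta,0)$. If $|w|\le\epsilon(\theta+r^2)^{1+\beta}$ on the parabolic boundary, then $|w|\le C\epsilon(\theta+r^2)^{1+\beta}$ everywhere.
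\end{lem}

\begin{proof}
Holomorphic functions solve the heat equation, so Lemma \ref{basic}(3) gives
\begin{equation}\label{dz}
|\partial z_l|^2\le C\sigma^{\mu_l-1}\quad\text{on }Q_\sigma .
\end{equation}
Let $\varrho=(\theta^A+r^{2A})^{1/A}$. It is a $C^2$ weighted homogeneous function of $(z,\theta)$, comparable to $\theta+r^2$. By \eqref{dz}, $|\partial\varrho|^2\le C\varrho$ and $|\ddb\varrho|\le C$ for $t\ge-\theta$.

Put $\tilde\varrho=\varrho+C_1(t+\theta)$ and $H=\tilde\varrho^{1+\beta}$. Then $\partial_tH\ge C_1\tilde\varrho^\beta$ and $|\ddb H|\le C\tilde\varrho^\beta$, with $C$ independent of $C_1$. Choose $C_1$ large. Small positive multiples of $H$ are then strict supersolutions of
\begin{equation}\label{weq}
\partial_tw=\log\frac{(\bar\omega+\ddb w)^n}{\bar\omega^n},
\end{equation}
and small negative multiples are strict subsolutions. The comparison principle finishes the proof.
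\end{proof}

We also use the parabolic small perturbation theorem of Y.~Wang \cite{Wa}, which extends that of Savin \cite{Sa}. Together with the Schauder estimates, it gives the following.

\begin{lem}\label{savin}
Let $w$ be a smooth solution of \eqref{weq} on a backward parabolic cylinder. If $\sup|w|$ is small enough, then $\|w\|_{C^l}\le C_l\sup|w|$ on the cylinder of half the size. The constants depend only on the cylinder and on the local geometry of $\bar\omega$.
\end{lem}

\section{The linearized flow}

The operator $\Delta_f=\Delta-\xi$ has discrete spectrum on $L^2(e^{-f}\omega_X^n)$ \cite{ChZ}. Let $\mathcal H$ be the space of real $L^2$ functions $h$ with $\Delta_fh=-h$ and $(J\xi)h=0$. Thus $f\in\mathcal H$. For $h\in\mathcal H$ put
\[
\eta_h=\operatorname{Re}\nabla^{1,0}h,\qquad h_t=\tau h\circ\Phi_s .
\]
The following lemma is of a familiar type; compare \cite{HS} for cones and the Matsushima theorems in \cite{CD,EZ}.

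\begin{lem}\label{spectrum}
The real eigenfunctions of $-\Delta_f$ with eigenvalue at most $1$ are spanned by $\mathcal H$ and by real parts of homogeneous holomorphic functions. For $h\in\mathcal H$, the field $\eta_h$ is real holomorphic and complete, and it commutes with $\xi$. Moreover $L_{\eta_h}\phi=h$ and $|h|+|\partial h|^2\le C(1+F)$.
\end{lem}

\begin{proof}
The Killing field $J\xi$ acts skew-symmetrically on each eigenspace. So it suffices to consider a complex eigenfunction $u$, with eigenvalue $\kappa$, such that $(\nabla^{1,0}f-\nabla^{0,1}f)u=\mu u$ for a real $\mu$. After conjugation we may assume $\mu\ge0$. For the weighted adjoint we have $\bar\partial^*\bar\partial u=(\kappa-\mu/2)u$. Since $X$ is complete, the Bochner--Kodaira formula gives
\[
(\kappa-\mu/2-1)\|\bar\partial u\|^2=\|\nabla^{0,1}\bar\partial u\|^2 .
\]
Let $\kappa\le1$. Then either $u$ is holomorphic and $\xi u=\kappa u$, or $\kappa=1$, $\mu=0$ and $\nabla^{1,0}u$ is holomorphic. This proves the first assertion and shows that $\eta_h$ is holomorphic. It commutes with $J\xi$, hence with $\xi$. Every point is carried into $B_1$ by some $\Phi_s$, so the flow of $\eta_h$ has a uniform existence time and is complete. Also $L_{\eta_h}\phi=\xi h-\Delta h=h$.

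If $f_0$ is large, then $\Delta_ff^2\le-\frac32f^2$ on $\{f>f_0\}$. The Dirichlet spectrum of this set therefore lies in $[3/2,\infty)$. Choose $C$ with $|h|\le Cf$ on $\{f=f_0\}$. On $\{f>f_0\}$ the function $(|h|-Cf)_+$ is a $W^{1,2}$ subsolution of $\Delta_f+1$ with zero boundary values, so it vanishes. Thus $|h_t|\le C\rho$. Since $\Box h_t=0$, the gradient bound follows from Lemma \ref{basic}(3).
\end{proof}

The fields $J\eta_h$ are Killing and preserve $f$, so their flows preserve $\mathcal H$. Hence the complete fields $\eta_h$, $J\eta_h$ span a finite-dimensional Lie algebra. It integrates to a connected Lie group $G$ of automorphisms of $X$, with $\Phi_s$ in its centre. The group $G$ preserves $X_0$, which is the set of points with bounded forward $\Phi$-orbit. By homogeneity, $r\circ\gamma/r\to1$ uniformly as $\gamma\to1$ in $G$. Let $|\gamma|$ be the distance from $\gamma$ to the identity. Since $L_{\eta_h}\bar\varphi=h_t$ and $L_{J\eta_h}\bar\varphi=0$, for small $|\gamma|$ we have
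\begin{equation}\label{gauge}
|\gamma^*\bar\varphi-\bar\varphi|\le C|\gamma|\rho .
\end{equation}
Fix $\beta\in(0,1)$ such that $-\Delta_f$ has no eigenvalue in $(1,1+\beta]$.

\begin{lem}\label{linear}
Let $\Box v=0$ and $|v|\le1$ on $Q_1$. There are $h\in\mathcal H$ and a pluriharmonic function $P$ on $X$ such that $\|h\|+\sup_{B_1}|P|\le C$ and
\[
|v-P-h_t|\le C\rho^{1+\beta}\quad\text{on }Q_1 .
\]
\end{lem}

\begin{proof}
Let $\chi$ be a cutoff function of $F_t+\tau$, equal to $1$ for small $\rho$ and supported where Lemma \ref{basic}(3) applies. Define $\tilde v$ by $\tilde v(\Phi_sx,s)=(\chi v)(x,t)$. Then $\partial_s\tilde v-\Delta_f\tilde v$ is bounded and supported in $\{1+F\ge ce^s\}$, so its $L^2$ norm is at most $Ce^{-3s}$. In an orthonormal eigenbasis $u_i$, Duhamel's formula gives
\[
\Big\|\tilde v(s)-\sum_{\kappa_i\le1}c_ie^{-\kappa_is}u_i\Big\|_{L^2}\le Ce^{-(1+\beta)s},\qquad |c_i|\le C .
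\]
By Lemma \ref{spectrum}, the finite sum has the form $P+h_t$ in the original variables. Interior estimates give $|v-P-h_t|\le C\tau^{1+\beta}$ on the part of $Q_1$ where $F_t\le4(n+1)\tau$.

On the remaining part, $F_t^{1+\beta}-2(n+1)\tau F_t^\beta$ is comparable to $\rho^{1+\beta}$, and it is a supersolution by \eqref{Ft}. A multiple of it dominates $|v-P-h_t|$ on the parabolic boundary of this part, hence inside.
\end{proof}

\section{Local stability}

Put $\alpha=\beta/2$.

\begin{theo}\label{stability}
There are $\epsilon_1$ and $C$, depending only on $X$, with the following property. Let $\varphi$ solve \eqref{MA} on $Q_1$, and suppose $\epsilon:=\sup_{Q_1}|\varphi-\bar\varphi|\le\epsilon_1$. Then there are $\gamma\in G$ with $|\gamma|\le C\epsilon$ and pluriharmonic functions $P_\sigma$ such that
\begin{equation}\label{decay}
\sup_{Q_\sigma}|\gamma^*\varphi-P_\sigma-\bar\varphi|\le C\epsilon\sigma^{1+\alpha},\qquad0<\sigma\le1/2 .
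\end{equation}
For each compact $K\subset X\times(-\infty,0)$ there is $\sigma_K>0$ such that
\begin{equation}\label{smooth}
\|\ddb(\mathcal R_\sigma\gamma^*\varphi)-\bar\omega\|_{C^l(K)}\le C_{K,l}\,\sigma^\alpha\qquad\text{for }\sigma\le\sigma_K .
\end{equation}
\end{theo}

\begin{lem}\label{onestep}
There are $\theta\in(0,1/4)$, $\epsilon_1$ and $C$ such that, for $\varphi$ as in the theorem, one can find $\gamma\in G$ with $|\gamma|\le C\epsilon$ and a pluriharmonic function $P$ on $X$ with
\[
\sup_{Q_\theta}|\gamma^*(\varphi-P)-\bar\varphi|\le\theta^{1+\alpha}\epsilon .
\]
\end{lem}

\begin{proof}
It suffices to find $\theta$ and $C$ such that every sequence $\varphi_j$ with $0<\epsilon_j\to0$ has a subsequence satisfying the conclusion. By Lemma \ref{savin}, a subsequence of $(\varphi_j-\bar\varphi)/\epsilon_j$ converges locally smoothly in the interior of $Q_1$ to a solution $v$ of $\Box v=0$ with $|v|\le1$. Let $P$ and $h$ be given by Lemma \ref{linear}, applied on $Q_{3/4}$. Put
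\[
\gamma_j=\exp(-\epsilon_j\eta_h),\qquad w_j=\gamma_j^*(\varphi_j-\epsilon_jP)-\bar\varphi .
\]
By \eqref{gauge}, $|w_j|\le C\epsilon_j$ on $Q_{1/2}$. For fixed $\theta$, $w_j/\epsilon_j\to v-P-h_t$ uniformly on the compact set $B_{1/2}\times\{-\theta\}$. So for large $j$ we have $|w_j|\le C\epsilon_j(\theta+r^2)^{1+\beta}$ on the parabolic boundary of $B_{1/2}\times[-\theta,0)$. Lemma \ref{barrier} gives $|w_j|\le C\epsilon_j\theta^{1+\beta}$ on $Q_\theta$. Here $C$ depends neither on $\theta$ nor on the sequence, and we choose $\theta$ with $C\theta^\beta\le\theta^\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stability}]
Starting with $\varphi_0=\varphi$, define $\varphi_{i+1}=\mathcal R_\theta\gamma_i^*(\varphi_i-P_i)$ by Lemma \ref{onestep}. Then $\sup_{Q_1}|\varphi_i-\bar\varphi|\le\theta^{i\alpha}\epsilon$ and $|\gamma_i|\le C\theta^{i\alpha}\epsilon$. The product $\gamma=\gamma_0\gamma_1\cdots$ converges in $G$. Up to a pluriharmonic function, $\mathcal R_{\theta^i}\gamma^*\varphi$ is the pullback of $\varphi_i$ by $\gamma_i\gamma_{i+1}\cdots$. Now \eqref{gauge} gives \eqref{decay}, and Lemma \ref{savin} gives \eqref{smooth}.
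\end{proof}

\begin{defi}
For a potential $\varphi$ defined near $X_0$ up to time $0$, let
\[
d(\varphi,\sigma)=\inf_{\gamma,P}\ \sigma^{-1}\sup_{Q_\sigma}|\gamma^*\varphi-P-\bar\varphi| .
\]
Here $\gamma\in G$ maps $B_\sigma$ into the domain of $\varphi$, and $P$ is pluriharmonic near $B_\sigma$. We call the flow \emph{convergent} if $d(\varphi,\sigma)<\epsilon_1$ for some $\sigma$.
\end{defi}

By \eqref{smooth}, a convergent flow satisfies the conclusion of Theorem \ref{main}.

\section{Flows on the compact manifold}

We now assume the hypotheses of Theorem \ref{main}. After composing the identification with some $\Phi_s$, we may suppose that $B_4\subset M$. On this set $p$ and $\pi$ have the same fibres, since holomorphic functions are constant on compact connected analytic sets. Thus the $z_l$ embed a neighbourhood of $z_0$ in $Z$. We may also suppose that $\omega_Z=\ddb\rho_Z$ there.

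Choose a weight $\phi_*$ on $M$ with $\omega(-T)=p^*\omega_Z+T\ddb\phi_*$, and put
\[
\hat\omega(t)=p^*\omega_Z+\tau\ddb\phi_*=(1-\tau/T)p^*\omega_Z+(\tau/T)\omega(-T).
\]
A KR flow in the classes $[\hat\omega(t)]$ exists up to time $0$ \cite{TZh}. It has the form
\begin{equation}\label{global}
\omega=\hat\omega+\ddb a,\qquad \partial_ta=\log(\omega^ne^{\phi_*}).
\end{equation}
On $B_4$ it has the potential $\varphi=a+\tau\phi_*+\rho_Z$.

\subsection{Construction of a convergent flow}

\begin{lem}\label{glue}
For small $T'>0$ there is a convergent solution of \eqref{global} on $M\times[-T',0)$.
\end{lem}

\begin{proof}
The function $\bar a=\bar\varphi-\tau\phi_*-\rho_Z$ solves \eqref{global} on $B_4$, and it is continuous up to $t=0$ by Lemma \ref{basic}(2). Let $\chi(z)$ be a cutoff function equal to $1$ near $z_0$. For small $c>0$ we have $\omega_Z+2c\ddb(\chi\log|z|^2)\ge0$. Hence, for large $C$, the function
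\[
a'=c\chi\log|z|^2-n\tau\log\tau+C\tau+C'
\]
is a subsolution of \eqref{global} on $(M\setminus X_0)\times[-T/2,0)$, with $\hat\omega+\ddb a'\ge(\tau/T)\omega(-T)$. Choose $C'$ so that $a'>\bar a+1$ near $\partial B_1$. Then choose $\delta$ so that $a'<\bar a-1$ on $B_\delta$. Set $\underline a=\max(\bar a,a')$ on $B_1$ and $\underline a=a'$ elsewhere. This function is continuous on $M\times[-T/2,0]$.

At time $-T'$ take a regularized maximum in place of the maximum. This is a smooth K\"ahler potential between $\underline a$ and $\underline a+T'$, equal to $\bar a$ on $B_\delta$. Let $a$ solve \eqref{global} with this initial value. By comparison, $a\ge\underline a$. Given $\epsilon>0$, choose a smooth function $a''$ on $M$ with $\epsilon\le a''-\underline a(\cdot,0)\le2\epsilon$. Then $a''+C_\epsilon(t+T')$ is a supersolution, and it dominates $a$ if $T'$ is small.

It follows that $w=a-\bar a$ tends to $0$ uniformly on $B_\delta\times[-T',0)$ as $T'\to0$. Moreover $w=0$ at time $-T'$. Lemma \ref{barrier}, rescaled by $2\delta$ and with $\beta=0$, gives $|w|\le o(1)(T'+r^2)$. Thus $d(\varphi,T')\to0$.
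\end{proof}

We join the initial value of this flow to the value of the given flow at time $-T'$ by a line segment. This defines a compact one-parameter family $\mathcal S$ of solutions of \eqref{global} on $[-T',0)$. By the maximum principle, the solutions depend continuously on the parameter in $L^\infty(M\times[-T',0))$. Hence \emph{the convergent flows form a non-empty open subset of $\mathcal S$}. It remains to prove that this subset is closed. From now on, constants are uniform over $\mathcal S$.

\subsection{Standard estimates}
Since $\Sc\ge-C$, we have $\partial_ta\le C$ and $a\le C$. The function $\tau\partial_ta+a+nt$ is therefore bounded above. It is bounded below because $\Box(\tau\partial_ta+a+nt)=\tr_\omega p^*\omega_Z\ge0$. The parabolic Schwarz lemma \cite{ST} gives $\Box\log\tr_\omega p^*\omega_Z\le C\tr_\omega p^*\omega_Z$. Combining the two, we obtain
\begin{equation}\label{schwarz}
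p^*\omega_Z\le C\omega,\qquad \omega^n\le Ce^{-\phi_*}.
\end{equation}
On $B_4$ we have $|a|\le C$, since $a\ge-C-\tau\partial_ta$, and
\begin{equation}\label{ricci-potential}
u:=\tau\partial_t\varphi+\varphi+nt\quad\text{satisfies}\quad\Box u=0,\quad|u|\le C .
\end{equation}

Let $K(x,t;y,t')$ be the heat kernel and $\nu_{x,t;t'}$ the corresponding probability measure. Perelman's entropy is uniformly bounded below on $\mathcal S$, so the following results apply.

\smallskip
(H1) There is a point $y_*$, called a centre, with $\int d_{t'}^2(y_*,\cdot)\,d\nu_{x,t;t'}\le C(t-t')$ and
\[
K(x,t;y,t')\le C(t-t')^{-n}\exp\Big(-\frac{d_{t'}^2(y,y_*)}{C(t-t')}\Big).
\]
The $W_1$-distance between two conjugate heat flows is non-decreasing in $t$ \cite{Ba1}.

(H2) $K\ge(4\pi(t-t'))^{-n}e^{-\ell}$, where $\ell$ is the reduced distance \cite{Pe}.

(H3) Write $K=(4\pi\tau')^{-n}e^{-b}$ with $\tau'=t-t'$. The $\nu_{x,t;t'}$-integral of $\tau'^2(|\Ric|^2+|\nabla^2b|^2+|\nabla b|^4)+b^2$ has uniformly bounded average over every small dyadic interval of $\tau'$ \cite{Ba3}.

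(H4) Consider a blow-up sequence of pointed flows whose pointed Nash entropies converge to the same constant at every scale. A subsequence $\mathbb F$-converges to a metric soliton. Its time slices are rescalings of one metric measure space, which is the completion of its regular part. The regular part is a gradient shrinking soliton whose potential is given by the limit of the heat kernels. The convergence is smooth on the regular part. Points at bounded distance from the centres, with uniformly bounded curvature on parabolic neighbourhoods, converge to regular points \cite{Ba2,Ba3}.

\subsection{The conjugate heat flow from the singular point}
Fix a minimum point $x_0$ of $f$. It is fixed by $\Phi_s$ and lies in $X_0$. Consider a convergent flow in $\mathcal S$, with $\gamma$ as in Theorem \ref{main}. Let $\nu_t$, $t<0$, be a subsequential limit of $\nu_{\gamma x_0,t_i;t}$ as $t_i\to0$. It is a smooth positive conjugate heat flow of mass one, and it inherits (H1)--(H3). Define
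\begin{gather*}
\nu=e^{-\psi_s}=\tau^{-n}e^{-b}\omega^n,\qquad k=\partial_s\psi_s,\\
q=\tau(2\Delta b-|\partial b|^2+\Sc)+b-n-\log W .
\end{gather*}
Up to an additive constant, $\int q\,d\nu$ is Perelman's $\mathcal W$-functional, so it is non-decreasing in $s$. For the flow $\bar\omega$ and the measure $\Phi_s^*(e^{-f}\omega_X^n)/W$ one has $k=f\circ\Phi_s$ and $q=0$. We write $(\ddb\psi)^n_+$ for the measure equal to $(\ddb\psi)^n$ where $\ddb\psi>0$, and to zero elsewhere.

\begin{lem}\label{harnack}
We have $q\le0$ and
\begin{equation}\label{super}
e^{-k}(\ddb\psi_s)^n_+\le We^q\nu .
\end{equation}
There are uniform constants $s_0$, $c$, $C$ such that $\psi_{s_0}\ge\phi-C$ on $B_1$ and
\begin{equation}\label{collar}
\psi_s\ge\phi+2ce^s\quad\text{on }B_1\setminus B_{1/2},\quad s\ge s_0 .
\end{equation}
\end{lem}

\begin{proof}
Multiply $e^{-f}$ by the fourth power of a cutoff function supported in $\{f\le R_i\}$, and transplant it to $M$ by $\gamma\circ\Phi_{\log|t_i|}$. Add a very small positive constant, and normalize to get a probability density at time $t_i$. Let $\nu^i$ be the resulting conjugate heat flow and $q^i$ its function $q$. If $R_i\to\infty$ slowly enough, \eqref{smooth} gives $\int|q^i|\,d\nu^i\to0$ at time $t_i$. Moreover the $W_1$-distance from $\nu^i_{t_i}$ to the Dirac mass at $\gamma x_0$ tends to $0$, so $\nu^i\to\nu$ by (H1).

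By Perelman's identity \cite[Proposition 9.1]{Pe}, the density of $q^i\nu^i$ is a subsolution of the conjugate heat equation. Hence $\int q^i_+\,d\nu^i\to0$ at all earlier times, and $q\le0$.

The conjugate heat equation reads $k=-\tau(\Delta b-|\partial b|^2)$, and $\tr_\omega\ddb\psi=\Delta b+\Sc$. Therefore
\[
\tau\tr_\omega\ddb\psi-n+b=q+k+\log W .
\]
Apply $y\le e^{y-1}$ to the eigenvalues of $\ddb\psi$ relative to $\omega/\tau$. This gives \eqref{super}.

Let $\vartheta$ be a smooth function on $Z$, equal to $|z|^2$ near $z_0$ and positive elsewhere. By \eqref{schwarz}, $|\Delta\vartheta|+|\nabla\vartheta|\le C$ on $M$, so $\int\vartheta\,d\nu\le C\tau$. The images in $Z$ of the centres thus tend uniformly to $z_0$. By \eqref{schwarz} again, the centres stay a definite distance from $B_1\setminus B_{1/2}$ for $s\ge s_0$. The remaining bounds now follow from (H1) and $\omega^n\le Ce^{-\phi_*}$.
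\end{proof}

\section{A priori estimate for convergent flows}

\subsection{Homogeneous sections}
A holomorphic section $S$ of $-mK_X$ is \emph{homogeneous of weight $\lambda$} if $\Phi_s^*S=e^{m\lambda s/2}S$. In that case
\begin{equation}\label{ode}
\xi\log(|S|^2e^{-m\phi})=m(\lambda-f).
\end{equation}
Backward orbits are bounded, so $\lambda\ge f_{\min}:=\min f$ if $S\neq0$. Let $V_m(\lambda)$ be the span of the homogeneous sections of weight at most $\lambda$. It is $G$-invariant. Put
\[
N_m=\frac{m^n}{(2\pi)^nn!},\qquad V(\lambda)=\int_{\{f\le\lambda\}}\omega_X^n .
\]

\begin{lem}\label{szego}
As $m\to\infty$, $\dim V_m(\lambda)/N_m\to V(\lambda)$. For each $\Gamma\in G$ there is $h_\Gamma\in\mathcal H$ such that
\[
\frac1{mN_m}\log\big|\det(\Gamma^*|_{V_m(\lambda)})\big|^2\longrightarrow\int_{\{f\le\lambda\}}h_\Gamma\,\omega_X^n .
\]
Both limits are locally uniform in $\lambda$.
\end{lem}

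\begin{proof}
Give sections the norm $\int_X|S|^2e^{-(m+1)\phi}$. By \eqref{ode} and Lemma \ref{basic}(1), for a homogeneous section this measure has finite moments of all orders. The flows of $J\eta_h$ act unitarily. Since $\log|\det|$ is additive, it suffices to treat $\Gamma=\exp\eta_h$, for which we take $h_\Gamma=h$.

The fields $J\xi$ and $J\eta_h$ generate a compact torus of isometries. Choose an orthonormal basis of weight vectors $S_i$, of weight $\lambda_i$ for $\xi$ and $\alpha_i$ for $\eta_h$. Put $\mathfrak m_i=|S_i|^2e^{-(m+1)\phi}$. By Tian's theorem for complete manifolds \cite{Ti}, \cite[Theorem 6.1.1]{MM},
\begin{equation}\label{tian}
N_m^{-1}\sum_i\mathfrak m_i\to\omega_X^n\quad\text{uniformly on compact sets.}
\end{equation}
We have $L_{\eta_h}\mathfrak m_i=(m\alpha_i-(m+1)h)\mathfrak m_i$, and similarly for $\xi$ and $f$. Integration by parts gives $\int f\,d\mathfrak m_i=m\lambda_i/(m+1)$ and
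\[
(m+1)\int\Big(h-\frac{m\alpha_i}{m+1}\Big)^2d\mathfrak m_i=\int|\partial h|^2\,d\mathfrak m_i\le C(1+|\lambda_i|).
\]
The same bound holds for $f$. So for bounded $\lambda_i$ the measure $\mathfrak m_i$ concentrates where $(f,h)=(\lambda_i,\alpha_i)$.

If $\lambda_i\ge\lambda+2\delta$, flowing by $\Phi$ for a short fixed time shows that $\mathfrak m_i\{f\le\lambda\}\le e^{-cm}\mathfrak m_i\{f\le\lambda+\delta\}$ for large $m$. By \eqref{tian}, these sections contribute $o(N_m)$ in total to $\{f\le\lambda\}$. Now integrate $1$ and $h$ against \eqref{tian} over the sublevel sets of $f$, and let $\delta\to0$.
\end{proof}

\subsection{The determinant estimate}

\begin{prop}\label{apriori}
Consider a convergent flow in $\mathcal S$. Suppose that $s_1>s_0$ and $\Gamma\in G$ satisfy $\Gamma(B_1)\subset B_1$ and $\Gamma^*\psi_{s_1}\le\phi+C_1$ on $B_1$.
\begin{enumerate}
\item We have $\displaystyle\int_{s_0}^{s_1}\!\!\int_M(1-e^q)\,d\nu\,ds\le C$.
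\item Let $\lambda>f_{\min}$ and $\delta,\epsilon>0$. For each $L\in[0,s_1-s_0]$ and all large $m$, there is a subspace of $V_m(\lambda)$ of codimension at most $\epsilon N_m$ on which
\[
\sup_{B_{1/2}}|S|^2e^{-m\psi_{s_1-L}}\le e^{m((\lambda+\delta)L+C')}\sup_{B_1}|\Gamma^*S|^2e^{-m\phi}.
\]
\end{enumerate}
Here $C=C(C_1)$ and $C'=C'(C_1,\lambda,\delta,\epsilon)$ are independent of the flow, $s_1$, $\Gamma$ and $L$.
\end{prop}

\begin{proof}
We fix the flow, $s_1$, $\Gamma$ and a large number $\Lambda$, and let $m\to\infty$. Terms $o(1)$ are uniform for $\lambda\le\Lambda$ and $s\in[s_0,s_1]$. With $c$ as in \eqref{collar}, define
\[
\|S\|_s^2=\int_{B_1}|S|^2\big(e^{-m\psi_s}+e^{-m(\phi+ce^s)}\big)\omega_X^n,\qquad
\|S\|_*^2=e^{-m(C_1+1)}\int_{B_1}|\Gamma^*S|^2e^{-m\phi}\omega_X^n .
\]
For large $m$ we have $\|S\|_*\le\|S\|_{s_1}$, since the Jacobian of $\Gamma$ does not depend on $m$. For a subspace $E\subset V_m(\lambda)$, let $D_E(s)$ and $D_E(*)$ be the logarithms of the Gram determinants of these norms in a fixed basis, divided by $mN_m$.

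Let $S_i$ be a $\|\cdot\|_s$-orthonormal basis of $E$, and put $\mathcal B=\sum|S_i|^2e^{-m\psi_s}\omega_X^n$ on $B_1$. Then
\begin{align*}
-N_mD_E'(s)&=\int k\,\mathcal B+ce^s\Big(\dim E-\int\mathcal B\Big)\\
&\ge\lambda\dim E-\int(\lambda-k)_+\mathcal B-(\lambda-ce^s)_+\dim V_m(\lambda).
\end{align*}
By \eqref{collar}, the mass of $\mathcal B$ on $B_1\setminus B_{1/2}$ is at most $e^{-mce^s}\dim E$. On $B_{1/2}$ we use the local holomorphic Morse inequality \cite{Be}: the Bergman measure of $m\psi_s$, divided by $N_m$, is uniformly bounded, and its pointwise upper limit is at most $(\ddb\psi_s)^n_+$. This measure dominates $\mathcal B$ for every $E$. Put
\[
I(\lambda,s)=\int_{B_1}(\lambda-k)_+(\ddb\psi_s)^n_++(\lambda-ce^s)_+V(\lambda).
\]
For $s\le s'$ we obtain
\begin{equation}\label{sub}
\mathcal E_{E,\lambda}(s,s'):=D_E(s)-D_E(s')-\lambda(s'-s)\frac{\dim E}{N_m}+\int_s^{s'}I(\lambda,\cdot)\ \ge\ -o(1).
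\end{equation}
For $E=V_m(\lambda)$ we denote this quantity by $\mathcal E_\lambda(s,s')$. It is additive in the interval. We also put $\mathcal J_\lambda=D_{V_m(\lambda)}(s_1)-D_{V_m(\lambda)}(*)\ge0$.

Since $\psi_{s_0}\ge\phi-C$, Lemma \ref{szego} gives
\[
\mathcal E_\lambda(s_0,s_1)+\mathcal J_\lambda\le CV(\lambda)-\int_{\{f\le\lambda\}}h_\Gamma\omega_X^n-\lambda V(\lambda)(s_1-s_0)+\int_{s_0}^{s_1}I(\lambda,s)\,ds+o(1).
\]
We integrate this against $e^{-\lambda}d\lambda$. Elements of $\mathcal H$ have weighted mean zero, so Fubini's theorem gives
\[
\int_\R e^{-\lambda}\!\int_{\{f\le\lambda\}}h_\Gamma\omega_X^n\,d\lambda=0,\qquad
\int_\R\lambda V(\lambda)e^{-\lambda}d\lambda=\int_X(f+1)e^{-f}\omega_X^n=W .
\]
Since $\int_\R(\lambda-k)_+e^{-\lambda}d\lambda=e^{-k}$, the inequality \eqref{super} gives
\[
\int_\R I(\lambda,s)e^{-\lambda}d\lambda\le W\int_Me^q\,d\nu+Ce^{-s}.
\]
Choosing first $\Lambda$ and then $m$ large, we conclude that
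\begin{equation}\label{budget}
\int_{f_{\min}}^\Lambda\big(\mathcal E_\lambda(s_0,s_1)+\mathcal J_\lambda\big)e^{-\lambda}d\lambda+W\int_{s_0}^{s_1}\!\!\int_M(1-e^q)\,d\nu\,ds\le C .
\end{equation}
Together with \eqref{sub}, this proves (1).

To prove (2), use \eqref{budget} and $q\le0$ to choose $\lambda'\in[\lambda,\lambda+\delta]$ with $\mathcal E_{\lambda'}(s_0,s_1)+\mathcal J_{\lambda'}\le C_2$, where $C_2=C_2(C_1,\lambda,\delta)$. By \eqref{sub} and additivity, both $\mathcal E_{\lambda'}(s_1-L,s_1)$ and $\mathcal J_{\lambda'}$ are at most $C_2+1$.

Take a basis $S_i$ of $V_m(\lambda')$ that is orthogonal for both $\|\cdot\|_{s_1-L}$ and $\|\cdot\|_{s_1}$, and write $\|S_i\|_{s_1-L}^2=e^{me_i}\|S_i\|_{s_1}^2$. Let $E$ be the span of those $S_i$ with $e_i\le\lambda'L$. Then
\[
N_m^{-1}\sum_i(e_i-\lambda'L)_+=\mathcal E_{\lambda'}(s_1-L,s_1)-\mathcal E_{E,\lambda'}(s_1-L,s_1)\le C_2+2 .
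\]
Put $C_3=2(C_2+2)/\epsilon$. It follows that $\|S\|^2_{s_1-L}\le e^{m(\lambda'L+C_3)}\|S\|^2_{s_1}$ on a subspace of codimension at most $\epsilon N_m/2$. Since $\|\cdot\|_*\le\|\cdot\|_{s_1}$, the bound on $\mathcal J_{\lambda'}$ gives in the same way $\|S\|_{s_1}^2\le e^{mC_3}\|S\|_*^2$ on such a subspace. Intersect both subspaces with $V_m(\lambda)$. For large $m$, the mean value inequality bounds the supremum over $B_{1/2}$ by $e^m\|S\|^2_{s_1-L}$, and (2) follows.
\end{proof}

\section{Convergence for all initial metrics}

\begin{prop}\label{entry}
There is $\sigma_0>0$ such that every convergent flow in $\mathcal S$ satisfies $d(\varphi,\sigma)<\epsilon_1/2$ for some $\sigma\in[\sigma_0,T']$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{entry}, a flow in $\mathcal S$ within uniform distance $\sigma_0\epsilon_1/2$ of a convergent flow is convergent. So the convergent flows form a closed subset of $\mathcal S$. This subset is also open and non-empty, hence it contains the given flow.
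\end{proof}

The rest of this section proves Proposition \ref{entry}. If it fails, there are convergent flows $\varphi^{(j)}$ in $\mathcal S$ and scales $\sigma_j\to0$ with
\begin{equation}\label{contra}
d(\varphi^{(j)},\sigma_j)<\epsilon_1/2\le d(\varphi^{(j)},2\sigma_j).
\end{equation}
Let $\gamma_j\in G$ be the limiting automorphism of the $j$-th flow, obtained from Theorem \ref{stability} at scale $\sigma_j$. For a small fixed $c_0>0$ put
\[
\tau_j=e^{-s_j}=c_0\sigma_j,\qquad\Gamma_j=\gamma_j\circ\Phi_{-s_j},\qquad\omega_j(t)=\tau_j^{-1}\omega^{(j)}(\tau_jt).
\]
\emph{We now use $\Gamma_j$ to identify $\Gamma_j^{-1}(B_4)\subset X$ with a subset of $M$.} Thus $\varphi_j=\mathcal R_{\tau_j}\gamma_j^*\varphi^{(j)}$ is a potential of $\omega_j$. We write $U_j^R=\Gamma_j^{-1}(B_R)$ for the original neighbourhoods, $\zeta=z\circ\Gamma_j$ for the original coordinates, and $\psi^j_s$ for the weight $\psi_{s_j+s}$ of the $j$-th flow. By \eqref{schwarz},
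\begin{equation}\label{zeta}
|\partial\zeta|_{\omega_j}^2\le C\tau_j .
\end{equation}
In particular, $\omega_j$-balls of bounded radius about $x_0$ lie in $U_j^{1/2}$ for large $j$.

If $c_0$ is small, \eqref{smooth} shows that $\omega_j$ is uniformly close to $\bar\omega$, in scale-invariant norms, on $\{r^2\le4\tau,\ \tau\le2\}$. Hence $\Sc(x_0,t)\le C/\tau$ for $\tau\le2$. Apply (H2) to paths that stay at $x_0$, or that leave $x_0$ only for $t\in[-1,-1/2]$. With (H1), this shows that the centres lie within $C\sqrt\tau$ of $x_0$ for $\tau\le1$. It also shows that $\psi^j_0\le\phi+C_1$ on $B_1$. So Proposition \ref{apriori} applies with $s_1=s_j$, $\Gamma=\Gamma_j$ and uniform constants. We pass to subsequences freely.

\subsection{Convergence of the metrics}

\begin{lem}\label{limit}
The pointed flows $(M,\omega_j(t),x_0)$, $t<0$, converge in the smooth Cheeger--Gromov sense to the self-similar flow $\bar\omega'$ of a shrinker $(X',f')$. The K\"ahler manifold $X'$ is isomorphic to $X$. The weights $\psi^j_s$ converge smoothly to $\psi'_s=\Phi_s'^*\phi'+\mathrm{const}$.
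\end{lem}

\begin{proof}
By Proposition \ref{apriori}(1), there are unit intervals in $[s_0,s_j/2]$ on which $\iint(1-e^q)\,d\nu\,ds\to0$. By (H3), $\iint q^2\,d\nu\,ds\le C$ on them, so $\iint|q|\,d\nu\,ds\to0$. The quantity $\int q\,d\nu$ is non-positive and non-decreasing. It therefore tends to $0$ uniformly for $s\ge s_j/2$.

Approximate $\nu$ by conjugate heat kernels based at $x_0$ at times very close to $0$. The Nash entropy is the time average of the $\mathcal W$-functional, which is uniformly bounded. So (H4) applies, and we obtain a metric soliton with model space $X'$.

Fix a radius $R$. By \eqref{smooth}, for small $\tau$ the ball of radius $R\sqrt\tau$ about $x_0$ is, after rescaling, smoothly close to the $R$-ball in $X$, uniformly in $j$. Moreover $x_0$ is within $C\sqrt\tau$ of a centre. The limiting time slices are homothetic, so every bounded subset of $X'$ is regular. Also $X$ is a pointed limit of $X'$ with base points in a bounded set. Thus $X'$ is a smooth complete shrinker isomorphic to $X$, and the convergence is smooth everywhere.
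\end{proof}

Primes denote objects on $X'$. Two soliton potentials normalized by \eqref{norm} differ by a translation in the flat factor, so $\min f'=f_{\min}$. Let $\Psi_j$ be the Cheeger--Gromov embeddings of larger and larger subsets of $X'$ into $M$. On a neighbourhood of $B_1$, the maps $\Psi_j^{-1}$ converge to a holomorphic embedding $\iota$ into $X'$. By \eqref{smooth},
\begin{equation}\label{tangent}
\sigma^{-1}\Phi_{\log\sigma}^*\iota^*\bar\omega'(\sigma t)\to\bar\omega(t)\quad\text{as }\sigma\to0 .
\end{equation}

\subsection{Convergence of the coordinates}
So far $\iota$ is only a local biholomorphism, and the entropy gives no control of the coordinates away from $B_1$. This is the purpose of Proposition \ref{apriori}(2).

\begin{lem}\label{homog}
Let $S_0$ be a non-zero homogeneous section of $-m_0K_X$ of weight $\lambda_0$. A subsequence of $\Psi_j^*S_0$ converges on $X'$ to a section that is homogeneous of weight $\lambda_0$ for $\Phi'$.
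\end{lem}

\begin{proof}
Fix $\delta>0$ and put $\lambda_1=f_{\min}+\delta$. Let $m$ be a large multiple of $m_0$. Multiplication by $S_0^{m/m_0}$ embeds $V_m(\lambda_1)$ into $V_{2m}((\lambda_0+\lambda_1)/2)$. Apply Proposition \ref{apriori}(2) to these two spaces, with $\epsilon$ small compared to $V(\lambda_1)>0$. For each $L$ and large $j$, a dimension count gives $S\in V_m(\lambda_1)$ with $\sup_{B_1}|S|^2e^{-m\phi}=1$ such that both $S$ and $S_0^{m/m_0}S$ satisfy its estimate. Put
\[
v_1=\tfrac1m\log|S|^2-\psi^j_{-L}-f_{\min}L,\qquad v_0=\tfrac1{m_0}\log|S_0|^2-\psi^j_{-L}-\lambda_0L .
\]
On $U_j^{1/2}$ the two estimates read
\begin{equation}\label{two}
v_1\le2\delta L+C_\delta,\qquad v_0+v_1\le3\delta L+C_\delta ,
\end{equation}
with $C_\delta$ independent of $j$ and $L$. Since $\partial_s\psi'_s=f'\circ\Phi'_s\ge f_{\min}$, for large $j$ we have $\psi^j_{-L}\le\psi^j_0-f_{\min}L+1$ on $B_1$. Hence $v_1\ge-C$ at some point of $B_1$.

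Fix large sublevel sets $K_1\Subset K_2\Subset K_3$ of $f'$, with $\iota(B_1)\subset K_1$. Pull everything back to $K_3$ by $\Psi_j\circ\Phi'_L$. For large $j$, the complex structure, the metric $e^{-L}\omega_j(-e^L)$ and the weight $\psi^j_{-L}$ become close to those of $X'$. So $\Delta v_0\ge-C$ and $\Delta v_1\ge-C$ on $K_3$, and $v_1\ge-C$ at a point of $K_1$. The $L^1$ estimate for subharmonic functions and the first inequality in \eqref{two} give $\int_{K_2}|v_1|\le C\delta L+C_\delta$. The second inequality and the mean value inequality then give
\begin{equation}\label{growth}
\sup_{K_1}v_0\le C\delta L+C_\delta ,
\end{equation}
where $C$ is independent of $\delta$ and $L$.

The sets $\Phi'_L(K_1)$ exhaust $X'$, so a subsequence of $\Psi_j^*S_0$ converges to a holomorphic section $S_0'$ with $\iota^*S_0'=S_0$. Since $\delta$ is arbitrary, \eqref{growth} gives
\begin{equation}\label{both}
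\sup_{\Phi'_{-s}(K_1)}\big(\tfrac1{m_0}\log|S_0'|^2-\psi'_s\big)\le-\lambda_0s+o(|s|)
\end{equation}
as $s\to-\infty$.

For large positive $s$, the set $\Phi'_{-s}(K_1)$ lies in an $\bar\omega'(t)$-ball of radius $C\sqrt\tau$ about $\iota(x_0)$. By \eqref{tangent}, it lies in $\iota\Phi_{-s}(K)$ for a fixed compact $K\subset X$. On it, $\iota^*\psi'_s$ and $\Phi_s^*\phi$ differ by a bounded amount, because both are within a constant of $-\log(\iota^*\bar\omega'/\tau)^n$. As $S_0$ is homogeneous, \eqref{both} also holds for $s\to+\infty$.

Expand $S_0'$ in a Fourier series for the compact torus generated by $J\xi'$. Each term is homogeneous and satisfies \eqref{both} in both directions. So each non-zero term has weight $\lambda_0$.
\end{proof}

\begin{cor}\label{chart}
The sets $U_j^{1/2}$ exhaust $X$, and $\omega_j\to\bar\omega$ smoothly on compact subsets of $X\times(-\infty,0)$.
\end{cor}

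\begin{proof}
By Theorem \ref{input}, finitely many homogeneous sections of some $-m_0K_X$ embed $X$ in a projective space. Apply Lemma \ref{homog} to them. Since the weights are preserved, $\iota_*\xi=\xi'$. So $\iota$ extends along the flows to an equivariant holomorphic embedding $X\to X'$. The flow $\iota^*\bar\omega'$ is then invariant under rescaling, and \eqref{tangent} shows that it equals $\bar\omega$. As $X$ is complete, $\iota$ is onto. In particular the limiting sections have no common zero, so $\Psi_j\to\iota^{-1}$ smoothly on compact sets.
\end{proof}

\subsection{Convergence of the potentials}
To contradict \eqref{contra}, we must extend the convergence up to time $0$.

\begin{lem}\label{uniform}
For every $R$ there are pluriharmonic functions $P_j$ near $B_R$ such that $\varphi_j-P_j-\bar\varphi\to0$ uniformly on $Q_R$.
\end{lem}

\begin{proof}
Let $\Omega=\{r^2<3R\}$. It is weakly pseudoconvex and $-K_X$ is positive, so $H^1(\Omega,\mathcal O)=0$. Hence $\ddb$ maps $C^\infty(\Omega)$ onto the Fr\'echet space of exact real $(1,1)$-forms. By the open mapping theorem, Corollary \ref{chart} and \eqref{MA}, there are pluriharmonic $P_j$ with $\varphi_j-P_j\to\bar\varphi$ locally uniformly on $\Omega\times(-\infty,0)$. Since $\Omega$ is homotopy equivalent to $X$, we have $P_j=\operatorname{Re}\tilde P_j$ with $\tilde P_j$ holomorphic.

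Put $\hat\varphi_j=\varphi_j-P_j-\tau\phi$, and let $u_j=\tau\partial_t\varphi_j+\varphi_j+nt$. The lower bound for the scalar curvature gives $\partial_t\hat\varphi_j\le C$ on $B_R\times[-1,0)$. With Lemma \ref{basic}(2), this yields the required upper bound for $\hat\varphi_j$. It also yields $\hat\varphi_j\ge u_j-P_j-C\tau$. So it suffices to show the following: given $\epsilon>0$, for small $\eta>0$ and then large $j$,
\begin{equation}\label{lower}
u_j-P_j\ge\bar\varphi_0-2\epsilon\quad\text{on }B_R\times[-\eta/2,0).
\end{equation}

Fix $x\in B_R$; the estimates will be uniform in $x$. Choose $\delta$ so that $\{|z-z(x)|\le2\delta\}$ lies in $B_{3R/2}$ and $\bar\varphi_0$ oscillates by less than $\epsilon/2$ on it. Let $\chi_\delta(z)$ be a cutoff function supported in this set and equal to $1$ where $|z-z(x)|\le\delta$. Let $\chi(z)$ be a cutoff function supported in $B_{2R}$ and equal to $1$ on $B_{3R/2}$. Put $\Xi=n\chi\log|z-z(x)|^2$.

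By \eqref{dz} and Corollary \ref{chart}, $\ddb\Xi\ge-C\omega_j(-\eta)$ for large $j$, with $C$ independent of $\eta$. For small $\eta$, the weight $\varphi_j(-\eta)/\eta+\Xi$ thus has curvature at least $\omega_j(-\eta)/2\eta$ on the interior of $U^4_j$, which is weakly pseudoconvex. Regard functions as $(n,0)$-forms with values in $-K_X$, and use the $L^2$ estimate \cite{De} to correct $\chi_\delta e^{\tilde P_j/2\eta}$. Since $e^{-\Xi}$ is not integrable near $x$, we get a holomorphic function $\mathcal F$ on the interior of $U_j^4$ with
\begin{equation}\label{peak}
|\mathcal F(x)|^2=e^{P_j(x)/\eta},\qquad
\|\mathcal F\|^2:=\int_{U_j^4}|\mathcal F|^2e^{-\varphi_j(-\eta)/\eta}\le C_\delta e^{-(\bar\varphi_0(x)-\epsilon)/\eta}.
\end{equation}

On $U_j^1\times[-\eta,0)$ consider
\[
H=|\mathcal F|^2\exp\Big(-\frac{u_j}\eta-\frac{C_2|\zeta-\zeta(x)|^2}{\tau_j\eta}-\frac{C_3(t+\eta)}\eta\Big).
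\]
By \eqref{ricci-potential}, $\Box u_j=0$ and $|u_j|\le C/\tau_j$. The mean value inequality in the original coordinates gives $|\mathcal F|^2\le e^{C/\tau_j\eta}\|\mathcal F\|^2$ on $U_j^1$. By \eqref{zeta}, $\zeta(x)\to0$. We can therefore choose $C_2$, independent of $j$ and $\eta$, so that $H\le\|\mathcal F\|^2$ near $\partial U_j^1$. By \eqref{zeta} again, we can then choose $C_3$ so that $\Box\log H\le0$.

So $(H-\|\mathcal F\|^2)_+$, extended by zero, is a subsolution of the heat equation on $M$. At $t=-\eta$ we have $e^{-u_j/\eta}\omega_j^n=e^ne^{-\varphi_j/\eta}$. By (H1), $H(x,t)\le C\eta^{-n}\|\mathcal F\|^2$ for $t\ge-\eta/2$. Taking logarithms and using \eqref{peak}, we get
\[
u_j(x,t)-P_j(x)\ge\bar\varphi_0(x)-\epsilon-C_\delta\,\eta\,(1+|\log\eta|).
\]
This proves \eqref{lower}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{entry}]
Lemma \ref{uniform} with $R=2/c_0$ gives $d(\varphi^{(j)},2\sigma_j)\to0$. This contradicts \eqref{contra}.
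\end{proof}

\section{Projective models}

To prove Theorem \ref{realization} we need a smooth projective Fano fibration containing the germ of $X$ along $X_0$. The natural compactification of $X$ is an orbifold, and resolving it may destroy the relative ampleness of $-K$. We pass instead to a branched cover, by a Bertini argument like that of Kresch and Vistoli \cite{KV}.

\begin{prop}\label{model}
For every shrinker $X$ there are a projective manifold $M$ and a morphism $p:M\to Z$ with connected fibres onto a normal projective variety, such that $-K_M$ is $p$-ample and $p$ is modelled on $X$ at some point.
\end{prop}

\begin{proof}
Let $N=\dim Y\ge1$, and let $o$ be the vertex of $Y$. Choose a one-parameter subgroup $\C^*$ of the torus in Theorem \ref{input} for which all $z_l$ have positive weights. Let it act on $\C^{N+1}$ by scalars, and set
\[
\mathcal X=\big((\C^{N+1}\setminus0)\times X\big)/\C^*\longrightarrow\mathcal Y=\big((\C^{N+1}\setminus0)\times Y\big)/\C^* .
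\]
These are locally trivial bundles over $\mathbb P^N$ with fibres $X$ and $Y$. So $\mathcal X$ is smooth, and it is projective over $\mathcal Y$ with relatively ample anticanonical bundle. The variety $\mathcal Y$ is open in $\bar{\mathcal Y}=\operatorname{Proj}\,\C[Y][y_0,\dots,y_N]$. Its complement is $\operatorname{Proj}\,\C[Y]$, which has dimension $N-1$.

Let $Z_1$ be the intersection of $N$ general very ample divisors of $\bar{\mathcal Y}$. It misses this complement, so it is a projective subvariety of $\mathcal Y$. By Bertini's theorem its preimage $M_1\subset\mathcal X$ is smooth of dimension $n$. By adjunction, $-K_{M_1}$ is ample over $Z_1$. In particular $M_1$ is projective.

The $N$ divisors meet the vertex section $\mathbb P^N\times\{o\}$ transversally in a non-empty finite set. Trivialize the bundles near one of these points. By the implicit function theorem, $Z_1$ is locally the graph of a holomorphic map from a neighbourhood of $o$ in $Y$ to $\mathbb P^N$. Over this graph, $M_1\to Z_1$ is isomorphic to $X\to Y$. Let $M$ be the component of $M_1$ containing this copy of $X_0$, and let $p$ be given by the Stein factorization of $M\to Z_1$.
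\end{proof}

\begin{proof}[Proof of Theorem \ref{realization}]
Choose an ample line bundle $L_Z$ on $Z$ such that $L=p^*L_Z-K_M$ is ample. A KR flow starting in $2\pi c_1(L)$ exists on $[0,1)$ \cite{TZh}, with limiting class $2\pi p^*c_1(L_Z)$. After a shift of time, Theorem \ref{main} gives the convergence, with base point $\gamma(x_0)$. Since $X$ is not flat, the curvature blows up as $t\to1$.
\end{proof}

\section{Appendix: Examples}

\subsection{Blow-downs and Fano bundles}

\begin{lem}\label{typeI}
In Theorem \ref{main}, suppose that $X=X_1\times\C^l$, where $X_1$ is compact or has quadratic curvature decay. Then $|\mathrm{Rm}|\le C/\tau$ on a fixed neighbourhood of $p^{-1}(z_0)$.
\end{lem}

\begin{proof}
After applying $\gamma$, rescaling and subtracting a pluriharmonic function, we may assume by \eqref{decay} that $\sup_{Q_2}|\varphi-\bar\varphi|$ is as small as we wish. A translation of $\C^l$ changes $\bar\varphi$ by a pluriharmonic function. So Theorem \ref{stability} applies to all small translates of $\varphi$, with uniform constants and with automorphisms close to the identity. It therefore suffices to bound the curvature near $X_1\times\{0\}$, for flows satisfying \eqref{decay} with $\gamma=1$ and small $\epsilon$.

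Rescale so that the point under consideration has $\rho=1$. Then either $\tau\ge1/2$, or its projection to $X_1$ stays away from the central fibre of $X_1$. In the second case $\bar\omega$ extends smoothly to $t=0$ near the point, by the curvature decay. In both cases Lemma \ref{savin} applies with uniform constants. Scaling back gives $|\mathrm{Rm}|\le C/\rho$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}(1) and (2)]
A blow-up with smooth centre is modelled on $\operatorname{Bl}_0\C^c\times\C^{n-c}$ at points of the centre, and on $\C^n$ elsewhere. The FIK shrinker on $\operatorname{Bl}_0\C^c$ has quadratic curvature decay \cite{FIK}. A fibre bundle is modelled on $N\times\C^{\dim Z}$ at every point. Apply Theorem \ref{main}, Lemma \ref{typeI} and the compactness of $Z$.
\end{proof}

\subsection{Toric manifolds}

\begin{proof}[Proof of Corollary \ref{examples}(3)]
The limiting class is nef, and $p$ is the toric morphism defined by the normal fan of its polytope. The bundle $-K_M$ is $p$-ample because $[\omega(t)]$ is K\"ahler. Let $z_0$ lie in a torus orbit of dimension $l$. Over the corresponding affine chart, $p$ is the product of a smooth toric Fano fibration $X_1\to Y_1$ with the identity of $(\C^*)^l$, and $z_0$ projects to the fixed point of $Y_1$. The manifold $X_1$ carries a toric shrinker, by \cite{WZ04} if it is compact, by \cite{WZ} in the parabolic case, and by \cite{CHTX} in general. So $p$ is modelled on the shrinker $X_1\times\C^l$ at $z_0$, and Theorem \ref{main} applies.
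\end{proof}

This argument uses only the germ of $p$ along a fibre. It therefore applies to every contraction that is locally toric. Examples are the standard flipping contractions, for which $X_1$ is the total space of $\mathcal O(-1)^{\oplus j}$ over $\mathbb P^i$ with $2\le j\le i$. Another example is a conic bundle at a reduced reducible fibre, where the model is the product of the shrinker of \cite{BCCD} with $\C^{n-2}$.

\end{document}
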